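\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Get}{\textsc{Get}}
\newcommand{\Inspect}{\textsc{Inspect}}
\newcommand{\Phase}{\textsc{Phase}}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\Decode}{\textsc{Decode}}
\renewcommand{\paragraph}[1]{\par\medskip\noindent{\bf #1.}}
\newcommand{\rulebox}[1]{\par\medskip\noindent\fbox{\begin{minipage}{0.97\textwidth}#1\end{minipage}}\par\medskip}

\title{Time--Space Trade-offs for Approximate Distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
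\maketitle

\begin{abstract}
For undirected connectivity, memory can be exchanged for time at a fixed rate. Given read-only access to a graph with $n$ vertices and $m$ edges, $S$ words of memory and $\tO(mn/S)$ time suffice [Feige, 1997]. For distances, the published polynomial-time algorithms still use $n^{1-o(1)}$ memory.

We show that essentially the same rate is available for distances once constant stretch is allowed. Our algorithms are randomized and apply to all undirected graphs with polynomially bounded integer lengths.
\begin{itemize}
\item For every constant $\delta>0$ and every $S\ge n^\delta$, the distance between two vertices can be approximated within a constant factor using $S$ words and $O(mn^{1+\delta}/S)$ time. In particular, $n^\delta$ words and $O(mn)$ time suffice.
\item For $S\ge\sqrt n$, the whole array of distances from a source can be approximated within $O(k^2)$ using $\tO(Sn^{1/k})$ words and $\tO(mn^{1+1/k}/S)$ time.
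\end{itemize}
We also prove that printing this array in order requires a time--space product of $\Omega(mn)$, for any polynomial stretch. At stretch $O(\log^2 n)$ and memory above $\sqrt n\,\poly(\log n)$, this determines the trade-off up to polylogarithmic factors for every edge density.
\end{abstract}

\section{Introduction}
Graph search takes linear time, but it keeps a record for every vertex. A random walk decides undirected connectivity with a constant number of words, but takes $O(mn)$ time. Aleliunas et al.~\cite{AKLLR} asked whether a spectrum of algorithms connects these extremes. Following~\cite{BKRU,BF}, Feige~\cite{Feige} showed that it does: $\tO(mn/S)$ time suffices for every memory size $S$. Kosowski~\cite{Kos} improved this to $\tO(m+n^2/S)$. In all these results the graph is read-only and only writable memory is counted.

\paragraph{Distances with little memory}
Graph search also computes distances, and for this task no comparable spectrum has been established. The short random walks behind the results above show that two vertices are connected, but may join them by a path far longer than a shortest one. Exact distance is NL-complete even in undirected graphs (see~\cite{Tan}). For directed reachability, the best memory bound in polynomial time is still the $n/2^{\Theta(\sqrt{\log n})}$ of Barnes, Buss, Ruzzo and Schieber~\cite{BBRS}. That bound was extended to weighted distances only recently, by Chakraborty, Datta and Shandilya~\cite{CDS}. Even for constant-factor approximation in general undirected graphs, we know of no published polynomial-time algorithm with $n^{1-\Omega(1)}$ memory. This leaves the following question.
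\begin{quote}\emph{Does the trade-off $T\approx mn/S$ extend from connectivity to approximate distances?}\end{quote}
We answer it affirmatively, up to an arbitrarily small polynomial factor, for every polynomial amount of memory.

\subsection{Additional related work}
\paragraph{Recursive contraction}
Barnes and Ruzzo~\cite{BR} decide undirected connectivity deterministically with $\tO(n^\delta)$ memory in time $n^{O(1/\delta)}$, by repeatedly contracting the graph onto landmarks without storing the contracted graphs. The subemulators of Andoni, Stein and Zhong~\cite{ASZ}, designed for parallel algorithms, are contractions that preserve distances up to a constant. These two works are the closest to our main construction.

\paragraph{Local computation}
Clusters that are recomputed on demand, by searching for a random center, appear in local algorithms for spanning subgraphs and spanners~\cite{LL,PRVY} and in write-efficient connectivity~\cite{BBF}. Aryanfard et al.~\cite{AHK} use landmark searches and implicit Euler tours for dynamic connectivity with bounded memory. We also use the bunches of Thorup and Zwick~\cite{TZ} and the clustering of Baswana and Sen~\cite{BS}, and we prove the properties of both that we need.

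\subsection{Our results and techniques}
Table~\ref{tab} compares our bounds with earlier ones.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}\hline
\bf Reference&\bf Problem&\bf Stretch&\bf Memory&\bf Time\\\hline\hline
\cite{Feige}&connectivity&--&$S$&$\tO(mn/S)$\\
\cite{Kos}&connectivity&--&$S$&$\tO(m+n^2/S)$\\
\cite{BR}&connectivity (deterministic)&--&$\tO(n^\delta)$&$n^{O(1/\delta)}$\\
\cite{CDS}&$s$--$t$ distance&$1$&$n/2^{\Theta(\sqrt{\log n})}$&$\poly(n)$\\\hline
Theorem~\ref{thm:main}&$s$--$t$ distance&$O_\delta(1)$&$S\ge n^\delta$&$O(mn^{1+\delta}/S)$\\
Theorem~\ref{thm:array}&distance array&$O(k^2)$&$\tO(Sn^{1/k})$, $S\ge\sqrt n$&$\tO(mn^{1+1/k}/S)$\\
Theorem~\ref{thm:lower}&distance array&$\poly(n)$&$S$&$\widetilde\Omega(mn/S)$\\\hline
\end{tabular}
\caption{Bounds for read-only undirected graphs. Tildes hide factors of $\poly(\log n)$.}\label{tab}
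\end{table}

\subsubsection{Constant stretch with $n^\delta$ memory}
\begin{theorem}[$s$--$t$ distance]\label{thm:main}
For every constant $\delta\in(0,1)$ and every $n^\delta\le S\le n$, a randomized algorithm with $S$ words of memory computes, w.h.p., a $(2/\delta)^{O(1/\delta)}$-approximation of $\dist(s,t)$ in $O(mn^{1+\delta}/S)$ time. It never underestimates the distance.
\end{theorem}

\paragraph{The direct approach and its cost}
Choose a $1/Q$ fraction of the vertices as landmarks and move each edge to the landmarks nearest its ends. A search through about $Q$ vertices finds such a landmark, so the contracted graph need not be stored and the step can be repeated. However, contraction removes vertices and not edges. After $i$ steps a vertex may have $Q^i$ edges, and one search then triggers $Q^{i+1}$ searches of the previous step. With $Q=n^\delta$ the time is $n^{\Theta(1/\delta)}$. To reach $mn/S$, a step that divides the number of vertices by $Q$ may multiply the cost of listing all edges by little more than $Q$.

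\paragraph{Idea (I) -- Cheap searches first}
We can afford a full search for every vertex, but not for every edge. So we first search only inside a sparse random sample. An edge needs no more work once both ends reach landmarks, or once a short detour is found. We then raise the sampling rate for the remaining edges. As in the sampling lemma of Karger, Klein and Tarjan~\cite{KKT}, the number of these edges falls as fast as the price of a search rises.

\paragraph{Idea (II) -- One landmark ends all nested searches}
A search must know which edges were discarded at lower rates, so searches call one another. We arrange that when any of them meets a landmark, all its callers can stop. Landmarks are sampled in proportion to the \emph{cost of recomputing} their adjacency lists. The whole recursion then costs as much as a single search.

\paragraph{Idea (III) -- Blocks and tours}
A contracted vertex has a long list of edges, with many duplicates, that can be read only sequentially. We cut the list at the edges leading to landmarks and remove duplicates within each block separately. This is a form of the neighborhood partitioning of Parter, Rubinfeld, Vakilian and Yodpinyanee~\cite{PRVY}. The new lists are tours around an implicit forest, so they can be resumed from any position at the next step.

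\subsubsection{The distance array with $\sqrt n$ memory}
The \emph{distance array} is the sequence $\dist(s,1),\dots,\dist(s,n)$, printed in this order on a write-only tape. With $\sqrt n$ words one contraction is enough, and a simpler form of Idea (I) gives a sharper result.

\begin{theorem}[Distance array]\label{thm:array}
For every integer $1\le k\le\lceil\log n\rceil$ and every $\sqrt n\le S\le n$, a randomized algorithm with $\tO(Sn^{1/k})$ words prints, w.h.p., an $O(k^2)$-approximation of the distance array in $\tO(mn^{1+1/k}/S)$ time.
\end{theorem}

\subsubsection{Lower bounds}
Taking $k=\lceil\log n\rceil$ gives a time--space product of $\tO(mn)$. A short argument by the method of Borodin and Cook~\cite{BC} shows that this is optimal.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $1\le d\le n/4$, $1\le\alpha\le\poly(n)$ and $\log n\le\sigma\le n/100$. Suppose that a randomized algorithm with $\sigma$ bits of memory prints an $\alpha$-approximation of the distance array with probability at least $2/3$. Then it makes $\Omega(mn/\sigma)$ probes in the worst case on weighted graphs with $m=\Theta(nd)$ edges.
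\end{theorem}

\subsection{Discussion}
Theorem~\ref{thm:lower} uses edge lengths and the order of the output. It says nothing about a single distance, and we do not claim that Theorem~\ref{thm:main} is optimal. In particular, we do not match Kosowski's connectivity bound on dense graphs. We also do not know whether the stretch in Theorem~\ref{thm:main} must grow as $\delta\to0$, or whether Theorem~\ref{thm:array} extends below $\sqrt n$ memory.

\subsection{Model Definition and Preliminaries}
\paragraph{Graph notation}
The input $G$ is a simple undirected graph on $[n]$ with $m\ge n$ edges (otherwise read $m$ as $n$), and $n$ is large. Lengths $w(e)$ are positive integers bounded by $\poly(n)$. The \emph{class} of $e$ is the least power of two $\lambda\ge w(e)$, so there are $O(\log n)$ classes. An $\alpha$-approximation of $x$ is a value in $[x,\alpha x]$. We write w.h.p.\ for probability $1-n^{-c}$ with an arbitrarily large constant $c$, and take union bounds over $\poly(n)$ events without comment.

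\paragraph{The read-only model}
We use a RAM with $\Theta(\log n)$-bit words. A \emph{probe} returns the degree of $v$, or the $i$th neighbor of $v$ with the length of that edge, or the position of a given neighbor in the array of $v$. This is the access assumed in~\cite{Kos}. The last probe is needed only for Theorem~\ref{thm:main}, and on sorted arrays it is a binary search. Random bits must be stored if they are to be used again.

\paragraph{Levels and records}
Given $k$, let $q\ge2$ be the least power of two with $q\ge n^{1/k}$. For a set of $\poly(n)$ items, take $h=O(k)$ such that $q^{h-1}$ is at least the number of items. Each item tosses coins $1,\dots,h-1$, each showing heads with probability $1/q$. Its \emph{level} is the number of initial heads. An item of a sequence is a \emph{record} if no earlier item has a higher level.

\begin{fact}\label{fact:rec}
W.h.p., $O(\log n)$ items have level $h-1$, and a fixed sequence of distinct items has $\tO(q)$ records.
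\end{fact}
\begin{proof}
The expected number of items of level $h-1$ is at most one. For $j<h-1$, fix coins $1,\dots,j$. W.h.p., coin $j+1$ shows heads for one of the first $\Theta(q\log n)$ items of level at least $j$, if there are that many. No later item of level $j$ is a record.
\end{proof}

\paragraph{Bunches}
Let $K$ be a graph and $Z\subseteq V(K)$, both independent of the vertex levels. For $j<h$ let $A_j$ consist of $Z$ and the vertices of level at least $j$, and let $A_h=Z$. Put $r(x)=\dist_K(x,Z)$. When $r(x)<\infty$, the \emph{bunch}~\cite{TZ} of $x$ is
\[B(x)=\bigcup_{j<h}\{z\in A_j:\dist_K(x,z)<\dist_K(x,A_{j+1})\}.\]
Its members are at distance less than $r(x)$. They are records in the order of distance from $x$, so $|B(x)|=\tO(q)$ w.h.p. By the triangle inequality, if $z\in B(x)$ then $z\in B(y)$ for every $y$ on a shortest $x$--$z$ path.

\begin{lemma}[Stretch of a contraction]\label{lem:jump}
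Let $\pi$ map the vertices with finite $r$ into a graph $D$, with $\dist_D(\pi(x),\pi(z))\le\Gamma r(x)$ whenever $z\in B(x)$. Let $P$ be a $u$--$v$ walk in $K$ of length $|P|$, with $r(u)<\infty$. If every edge $xy$ of $P$ satisfies $\dist_D(\pi(x),\pi(y))\le\Gamma(r(x)+h\,w(xy))$, then
\[\dist_D(\pi(u),\pi(v))\le\Gamma\,(9h|P|+3r(u)).\]
\end{lemma}
\begin{proof}
Suppose that $B(x)\cap B(y)=\emptyset$ and let $\ell=\dist_K(x,y)$. We claim that $x$ and $y$ are both within $j\ell$ of $A_j$. This holds for $j=0$. The vertex of $A_j$ nearest to $x$ is missing from $B(x)$ or from $B(y)$, and either case gives $\dist_K(y,A_{j+1})\le(j+1)\ell$. The same holds with $x$ and $y$ exchanged. Thus $r(x)\le h\ell$. Consequently, if $h\,\dist_K(x,y)<r(x)$ then the bunches meet, $r(y)\le2r(x)$, and $\dist_D(\pi(x),\pi(y))\le3\Gamma r(x)$.

Now cut $P$ into pieces. From the current vertex $x$, advance to the last vertex $y$ at distance less than $r(x)/h$ along $P$ (take $y=x$ if $r(x)=0$), and then take one more edge. A piece of length $\ell$ has $r(x)\le h\ell$, so it contributes at most $3\Gamma r(x)+\Gamma(2r(x)+h\ell)\le6\Gamma h\ell$. A final piece without the extra edge contributes at most $3\Gamma(r(u)+|P|)$.
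\end{proof}

\paragraph{Paper organization}
Sections~\ref{sec:sqrt} and~\ref{sec:main} prove Theorems~\ref{thm:array} and~\ref{thm:main}, treating random choices as fully independent and freely available. Section~\ref{sec:indep} replaces them by short seeds. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Algorithm for $\sqrt n$ Memory}\label{sec:sqrt}
We define a graph $D$ on $\tO(S)$ landmarks, list its edges without storing them, and approximate its distances from that list.

\subsection{Clustering with partial neighborhoods}
The following is a variant of the clustering of~\cite{BS}. Fix a class $\lambda$ and a vertex set $Z$. For each vertex $x$ and round $j=1,\dots,h$, let $N_j(x)$ be a list that starts with $x$ and continues with some of its class-$\lambda$ neighbors. These lists are independent of the levels.

\rulebox{\textbf{Clustering.} Put $c_0(x)=x$. In round $j$, let $L_j(x)$ list the values $c_{j-1}(y)\ne\bot$ for $y\in N_j(x)$. Let $c_j(x)$ be the first entry of $L_j(x)$ in $Z$; failing that, its first entry in $A_j$; failing that, $\bot$.}

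The \emph{associates} of $x$ are the values $c_j(x)\neq\bot$, together with the entries of $L_j(x)$ for those $j$ with $c_j(x)=\bot$. They are within distance $h\lambda$ of $x$. An edge of class $\lambda$ is \emph{settled} if its ends share an associate, or if both have an associate in $Z$.

\begin{lemma}\label{lem:cluster}
(i) W.h.p., $O(q\log n)$ distinct entries of $L_j(x)$ precede its first entry in $A_j$, or its end if there is none. Hence $x$ has $\tO(q)$ associates.
(ii) Every unsettled edge can be written as $xy$ so that, for some $j$, we have $c_j(x)=\bot$, $c_{j-1}(y)\ne\bot$ and $c_{j-1}(y)\notin L_j(x)$.
\end{lemma}
\begin{proof}
(i) The list lies in $A_{j-1}$ and depends only on coins $1,\dots,j-1$. For $j<h$ use coin $j$ as in Fact~\ref{fact:rec}. For $j=h$ use the first part of that fact.

(ii) The values $c_h$ at the two ends are not both in $Z$, so one of them is $\bot$. Take the first round $j$ in which an end $x$ gets $\bot$. Then $c_{j-1}(y)$ is an associate of $y$, and so it is not an associate of $x$.
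\end{proof}

\begin{lemma}[Distances from an edge list]\label{lem:stream}
Let $D$ be a multigraph on a stored set of $\nu\le n$ vertices, with lengths at most $\poly(n)$. Using $h$ passes over a fixed list of its edges, one can compute $O(k)$-approximate distances from a given vertex. W.h.p.\ this takes $\tO(q\nu)$ words, and $\tO(q\nu)$ time plus $\tO(1)$ time per edge.
\end{lemma}
\begin{proof}
Cluster every class with $Z=\emptyset$, letting $N_j(x)$ contain all neighbors in the order of the list. Round $j$ takes one pass, in which $x$ collects distinct entries until one lies in $A_j$. By Lemma~\ref{lem:cluster} this fits in memory, and the ends of every edge share an associate. Join each vertex to its class-$\lambda$ associates by edges of length $h\lambda$ and run Dijkstra's algorithm. The stretch is at most $4h$.
\end{proof}

\subsection{Exact and sampled searches}
Let $d=\lceil m/n\rceil$, and give $v$ the \emph{mass} $\deg(v)+d$. The stored set $Z$ of landmarks contains $s$, and contains each other vertex independently with probability $\min\{1,(\deg(v)+d)S/m\}$. W.h.p.\ $|Z|=O(S)$. In any vertex order fixed independently of $Z$, the vertices before the first landmark w.h.p.\ have total mass at most $M=\Theta((m/S)\log n)$. There are then at most $M/d=\tO(S)$ of them, as $S\ge\sqrt n$.

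\paragraph{Exact search}
Run Dijkstra's algorithm from $x$, breaking ties by name, until it extracts a landmark $\pi(x)$. At most $M/d+1$ vertices are extracted, so the queue need keep only that many entries. This gives $\pi(x)$, $r(x)$, and $B(x)$ with its distances, or shows that $r(x)=\infty$. It takes $\tO(M)$ time and $\tO(S)$ words.

\paragraph{Sampled search}
For each power of two $g\le2d$, split the adjacency arrays into blocks of $g$ positions. For each round $j$, draw $\Theta(\log n)$ independent functions from a pairwise independent family mapping block numbers to offsets. Each function selects one position per block. Let $N_j(x)$ be $x$ followed by its class-$\lambda$ neighbors at the selected positions. We call the result the \emph{$(\lambda,g)$-clustering}.

\begin{lemma}\label{lem:sample}
W.h.p., in the $(\lambda,g)$-clustering:
\begin{compactenum}[(i)]
\item the associates of a vertex can be found in $\tO(M/g)$ time with $\tO(S)$ words, and
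\item $\tO(nqg)$ edges of class $\lambda$ are unsettled, and none are if $g=1$.
\end{compactenum}
\end{lemma}
\begin{proof}
\textbf{(i) Time.} Evaluate $c_j(x)$ by memoized depth-first recursion, returning as soon as a value in $Z$ appears. Since $N_j(y)$ starts with $y$, we test $y\in Z$ before reading its array. The first landmark visited ends all pending calls, and until then the run is the same as with $Z=\emptyset$. So the vertices whose arrays are read have mass at most $M$. Each such $y$ costs $\tO(1+\deg(y)/g)$, for a total of $\tO(M/d+M/g)=\tO(M/g)$.

\textbf{(ii) Count.} Fix a set of at least $g$ positions. The number selected by one function is a sum of pairwise independent indicators with mean at least one, so it is positive with probability at least $1/2$. Hence w.h.p.\ the set contains a selected position.

Fix $x$ and $j$. Label each class-$\lambda$ neighbor $y$ of $x$ by $c_{j-1}(y)$, omitting $\bot$. The labels are independent of the functions of round $j$. Let each label occurring at least $g$ times form a group. Pack the other labels into groups of between $g$ and $2g$ positions, leaving fewer than $g$ positions over. W.h.p.\ every group contributes a different entry to $L_j(x)$. If $c_j(x)=\bot$, there are therefore $O(q\log n)$ groups, and $O(gq\log n)$ neighbors have a label outside $L_j(x)$. For $g=1$ no neighbor does. Now apply Lemma~\ref{lem:cluster}(ii).
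\end{proof}

\subsection{The final algorithm}
For $\ell\ge\dist(x,z)$, to \emph{join $x$ to $z$ at length $\ell$} is to run both exact searches and list the edge $\pi(x)\pi(z)$ with length $r(x)+\ell+r(z)$. Nothing is listed if $r(x)=\infty$.

\rulebox{\textbf{The edge list of $D$.}
\begin{compactenum}[(1)]
\item Join every $x$ to every $z\in B(x)$ at length $\dist(x,z)$.
\item For all $\lambda$ and $g$, join every $x$ to its associates in the $(\lambda,g)$-clustering at length $h\lambda$.
\item For every edge, of class $\lambda$ say, try the values of $g$ in decreasing order until it is settled. If its ends then have associates $a,a'\in Z$, list one such edge $aa'$ with length $(2h+1)\lambda$.
\end{compactenum}}

\begin{proof}[Proof of Theorem~\ref{thm:array}]
Apply Lemma~\ref{lem:stream} to $D$ and $s$. For $v=1,\dots,n$, run an exact search and print $r(v)$ plus the estimate for $\pi(v)$, or $\infty$ if $r(v)=\infty$.

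\textbf{(i) Resources.} The memory is $\tO(qS)$. Rules (1) and (2) take $\tO(nqM)$ time. In rule (3), the first value of $g$ exceeds $d$ and takes $\tO(mM/d)=\tO(nM)$ time. A later value $g$ is tried only on edges unsettled at $2g$, and takes $\tO(nqg\cdot M/g)$ time. The total is $\tO(nqM)=\tO(mnq/S)$.

\textbf{(ii) Stretch.} No edge of $D$ is shorter than the distance between its ends. Rule (1) lists edges of length at most $4r(x)$, and rule (2) edges of length at most $2r(x)+2h\lambda$. Every edge $xy$ is settled for some $g$, so
\[\dist_D(\pi(x),\pi(y))\le2r(x)+2r(y)+(6h+1)\lambda=O(r(x)+h\,w(xy)).\]
Lemma~\ref{lem:jump} applies with $\Gamma=O(1)$ and $r(s)=0$. It gives $\dist_D(s,\pi(v))=O(k)\,\dist(s,v)$. Also $r(v)\le\dist(s,v)$, and Lemma~\ref{lem:stream} loses one more factor $O(k)$.
\end{proof}

\section{Algorithm for $n^\delta$ Memory}\label{sec:main}
Fix a constant integer $\kappa\ge2$, and let $k=\kappa^2$ and $Q=q^\kappa=\Theta(n^{1/\kappa})$. Any fixed power of $\log n$ is now $o(q)$. Exponents written as $O(1)$ do not depend on $\kappa$.

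\subsection{High-level overview}
Our contracted graphs support only sequential access to their lists, and different entries may have very different costs.

\begin{definition}[Linked graph]
A \emph{linked graph} is a multigraph with positive integer lengths in which every edge has a \emph{dart} at each end. Every vertex has one more dart, its \emph{head}, which serves as its name. The darts at a vertex are ordered cyclically. A deterministic procedure $\Get(e)$ returns the vertex of the dart $e$ and the next and previous darts. If $e$ is not a head, it also returns the length, the opposite dart and that dart's vertex.

Each call makes at least one probe to $G$. The \emph{cost} $E(x)$ of a vertex is the number of probes made by calling $\Get$ once on each of its darts. The cost of the graph is $\sum_xE(x)$.
\end{definition}

Darts have $O(\log n)$-bit names. The input $G$ is a linked graph of cost $O(m)$.

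\begin{lemma}[Reduction]\label{lem:reduce}
Let $H$ be a linked graph containing $s$ and $t$, with at most $\nu$ vertices, lengths at most $W$ and cost at most $C$. Here $Q\le\nu\le n\le C$ and $W,C\le n^{O(1)}$ are given. A random seed of $Q^{O(1)}$ words defines a linked graph $H'$ containing $s$ and $t$, with $\dist_{H'}(s,t)\ge\dist_H(s,t)$, such that with probability $1-o(1)$:
\begin{compactenum}[(i)]
\item $H'$ has at most $q\nu/Q$ vertices and lengths at most $qQW$,
\item $\dist_{H'}(s,t)\le k^{O(1)}\dist_H(s,t)$, and
\item $H'$ has cost at most $q^4QC$. Apart from its calls to $H$, its procedure $\Get$ uses $Q^{O(1)}$ words, and $Q^{O(1)}$ time per such call.
\end{compactenum}
\end{lemma}

We ignore loops of $H$ and round each length up to its class. Section~\ref{sec:blocks} deals with long lists, Section~\ref{sec:phases} sparsifies what remains, and Section~\ref{sec:local} evaluates the sparsification locally. Sections~\ref{sec:build} and~\ref{sec:access} define $H'$ and its procedure $\Get$.

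\subsection{Cutting lists into segments}\label{sec:blocks}
Let $Z_0$ contain $s$, $t$, and each other vertex with probability $1/Q$. The remaining vertices are \emph{ordinary}. The class-$\lambda$ darts at an ordinary vertex $x$, if there are any, form the \emph{bundle} $(x,\lambda)$. A dart of a bundle is a \emph{gate} if it leads to $Z_0$. A bundle with a gate is \emph{gated}, and we cut it into \emph{segments}, each running from one gate up to but excluding the next.

\paragraph{Removing duplicates}
Give the edges of $H$ levels. An edge \emph{beats} a parallel edge of the same class if its pair (level, name) is larger. The \emph{look-back} from a non-gate dart $e$ of a bundle walks backwards around the vertex. It stops at a gate of that bundle, at an edge that beats the edge of $e$, or at $e$ itself. An edge with two ordinary ends is \emph{main} if neither of its look-backs stops at an edge that beats it.

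Among parallel edges of one class between ordinary vertices, the best is always main. It is the only main one if either bundle is ungated. For a main edge, the look-backs also reveal which of its bundles are gated and which segments contain its darts.

\paragraph{Tying segments together}
List the gates of a bundle starting from the head. As in a skip list, \emph{tie} every gate but the first to the nearest earlier gate of higher level, or to the first gate if there is none. The ties form a tree of depth at most $h$.

\begin{lemma}\label{lem:blocks}
W.h.p.:
\begin{compactenum}[(i)]
\item every segment and every ungated bundle leads to at most $\Delta=O(Q\log n)$ distinct vertices,
\item all look-backs together take $\tO(qQC)$ probes, and
\item each gate has $\tO(q)$ ties, and finding the ties of each gate separately takes $\tO(qC)$ probes in total.
\end{compactenum}
\end{lemma}
\begin{proof}
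(i) Fix a starting position and a class. One of the first $\Delta-1$ distinct neighbors that follow lies in $Z_0$ w.h.p., if there are that many.

(ii) Fix a dart $f$ and a class $\lambda$. A look-back of that class that reaches $f$ starts in the gate-free stretch after $f$, which leads to at most $\Delta$ vertices. For each such vertex, list the class-$\lambda$ edges to it in the order in which they follow $f$. Only look-backs from records of this list reach $f$. By Fact~\ref{fact:rec}, $f$ is accessed $\tO(qQ)$ times.

(iii) The parent of a gate $f$ is found by scanning backwards to a gate of higher level or to the head. For its children, scan forwards to a gate of at least its level or to the head; if $f$ is the first gate, scan all the way to the head. The children are the records among the gates passed. Now fix a position. Backward scans passing it start at records among the gates after it. Forward scans passing it start at the first gate or at gates of pairwise distinct levels. So every dart is accessed $\tO(q)$ times.
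\end{proof}

\subsection{Sparsification by sampled searches}\label{sec:phases}
Let $\bar E=C/\nu\ge1$ and $\mu(y)=1+E(y)/\bar E$, so that $\sum_y\mu(y)\le2\nu$. For $i=1,\dots,\kappa$, put $p_i=q^i/Q$ and give each ordinary vertex a uniform value $R_i(y)\in(0,1]$. Let $Y_i=\{y:R_i(y)\le p_i\}$. Note that $Y_\kappa$ contains all ordinary vertices. A vertex $y\in Y_i$ is \emph{promoted in phase $i$} if $QR_i(y)\le\mu(y)$. The vertex set of $H'$ consists of $Z_0$ and the vertices promoted in some phase. Its expected size is $O(\nu/Q)$.

We process the main edges of each class $\lambda$ separately. Within a class, a vertex (or its bundle) is either \emph{anchored} or \emph{free}. Initially the anchored bundles are the gated ones. An edge is \emph{live} if it has a free end and has not been \emph{covered}. Unless stated otherwise, these words in the rules below refer to the start of the phase.

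\rulebox{\textbf{Phase $i$, for $i=1,\dots,\kappa$.}
\begin{compactenum}[(1)]
\item \emph{Mark} every live edge with an end in $Y_i$.
\item A \emph{route} from a free vertex $x$ is a path of $0$ to $2k$ live edges whose vertices after $x$ are free, lie in $Y_i$, and are not promoted in phase $i$. It \emph{escapes} if its last vertex has an \emph{escape edge}: a main edge to a vertex promoted in phase $i$, or a live edge to an anchored vertex of $Y_i$. If some route from $x$ escapes, then $x$ becomes anchored. Its \emph{pointer} is the first edge of a shortest such route extended by its escape edge.
\item A \emph{detour} for an edge is a path of $2$ to $2k$ live edges between its ends, with all inner vertices in $Y_i$. Consider a live edge with two free ends, at least one of which stays free in step (2). It becomes covered if it has a detour.
\end{compactenum}}

Ties in step (2) are broken by the search order of Section~\ref{sec:local}. We will use three consequences of the rules. All edges of a detour are marked. An edge that is live when one end is already anchored is never covered. An edge that is never marked and never covered ends up with two anchored ends, since phase $\kappa$ marks every live edge.

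\begin{lemma}[Live edges]\label{lem:live}
In each class, the expected number of edges live at the start of phase $i$ is $O(q^2\nu/p_i)$. Hence the expected number of marked edges is $O(q^2\nu)$.
\end{lemma}
\begin{proof}
For $i=1$ there are at most $\nu\Delta\le qQ\nu=q^2\nu/p_1$ live edges, by Lemma~\ref{lem:blocks}(i). Now fix the state at the start of phase $i$. An edge that is live after the phase is of one of two kinds.

In the first kind, one end was already anchored. Suppose that a free vertex has $a$ live edges to anchored vertices. These vertices are distinct, and it stays free only if none of them is in $Y_i$. Since $a(1-p_i)^a\le1/p_i$, the expected number of such edges is at most $\nu/p_i$.

In the second kind, both ends were free and the edge has no detour. Let $X$ be the set of all live edges with these two properties. Whether $xy\in X$ does not depend on $R_i(x)$ or $R_i(y)$. So the expected number of edges of $X$ with both ends in $Y_i$ is $p_i^2\,\mathbb E|X|$. These edges form a simple graph on $Y_i$ with no cycle of length at most $2k+1$, because such a cycle would give a detour. By the Moore bound there are at most $|Y_i|^{1+1/k}+|Y_i|\le2q|Y_i|$ of them. Thus $\mathbb E|X|\le2q\nu/p_i=2q^2\nu/p_{i+1}$.

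Finally, phase $i$ marks each live edge with probability at most $2p_i$.
\end{proof}

\subsection{Local evaluation of the phases}\label{sec:local}
To \emph{store} a vertex is to walk around it and record, for each bundle, either that it is gated or its main edges. This needs $\tO(\Delta)$ words.

For $y\in Y_i$, the procedure $\Inspect(y,i)$ begins to store $y$ while counting probes to $G$. As soon as the count reaches $(QR_i(y)-1)\bar E$, it abandons the walk and reports that $y$ is promoted. Otherwise $y$ is stored, and it is not promoted in phase $i$. Either way it makes at most $\min\{\mu(y),Qp_i\}\bar E$ probes.

Fix a class. A vertex $x$ is \emph{ready for phase $i$} if it is stored, its bundle is ungated, and the following procedure has returned ``free'' on $(x,j)$ for all $j<i$. Results of both procedures are remembered within a computation.

\rulebox{\textbf{$\Phase(x,i)$, for $x$ ready for phase $i$.}
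Search breadth-first from $x$, expanding vertices of depth at most $2k$. To expand $u$, do the following for each main edge $uy$ with $y\in Y_i$, in order of name.
\begin{compactenum}[(A)]
\item Call $\Inspect(y,i)$. If $y$ is promoted or its bundle is gated, return ``anchored''.
\item For $j=1,\dots,i-1$: if $uy$ is covered in phase $j$, go to the next edge. Otherwise call $\Phase(y,j)$, and if it returns ``anchored'', return ``anchored''.
\item Add $y$ to the search, if it is new and its depth is at most $2k$.
\end{compactenum}
If the search ends, return ``free'' and the set of vertices expanded.}

\begin{observation}\label{obs:cover}
Let $uy$ be live at the start of phase $j$. If $u$ is ready for phase $j+1$ and $y$ is ready for phase $j$, then the remembered data determine whether $uy$ is covered in phase $j$.
\end{observation}
\begin{proof}
Since $u$ stays free, no inner vertex of a detour is anchored or promoted: the first such vertex would give an escape. So all inner vertices were expanded by $\Phase(u,j)$, and they are ready for phase $j$. By induction on $j$, we know which edges between vertices ready for phase $j$ are live at its start.
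\end{proof}

By induction on $i$, together with this observation, the procedure is correct. Indeed, suppose that $y$ becomes anchored in step (B). Then $uy$ has not been covered and never will be, and $u$ is free at the start of phase $i$. So $uy$ is an escape edge. If step (C) is reached, then $y$ is free and $uy$ is live. The search therefore follows exactly the routes from $x$ and finds a shortest escape, which gives the pointer.

A \emph{run up to phase $i$} starts from one stored vertex and makes calls $\Phase(\cdot,j)$ with $j\le i$, possibly in several classes, with a shared memory. Each call is determined by earlier results, and the run ends at the latest when a call returns ``anchored''. We use $\poly(n)$ different runs.

\begin{lemma}[Cost of a run]\label{lem:run}
W.h.p., a run up to phase $i$ makes $\tO(Q)$ inspections and $\tO(Qp_i\bar E)$ probes.
\end{lemma}
\begin{proof}
All probes occur in inspections. A reported promotion ends all pending calls, and so ends the run. Condition on $Y_1,\dots,Y_\kappa$. Until a promotion is reported, the run inspects a fixed sequence of distinct pairs $(y,j)$. The values $R_j(y)$ of these pairs are independent and uniform in $(0,p_j]$. Put $a=\min\{\mu(y),Qp_j\}\ge1$. The inspection makes at most $a\bar E$ probes and reports a promotion with probability $a/(Qp_j)\ge a/(Qp_i)$. Hence w.h.p.\ the values $a$ sum to $O(Qp_i\log n)$ over the run.
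\end{proof}

\paragraph{The core graph}
A \emph{core edge} is a marked edge with an end that is still free after phase $\kappa$. Both of its bundles are ungated, since a main edge to a gated bundle would be an escape edge in phase $\kappa$. Let $K$ have the ordinary vertices and a new vertex $\star$. Its edges are the core edges of all classes, and an edge $x\star$ of length $\lambda$ for each finally anchored bundle $(x,\lambda)$. Define $r(x)$ and $B(x)$ in $K$ with $Z=\{\star\}$ and fresh vertex levels. The \emph{exit} of $x$ is the anchored bundle $(y,\lambda)$ that lexicographically minimizes $(\dist_K(x,y)+\lambda,\,y,\,\lambda)$. Every vertex on a shortest $x$--$y$ path has the same exit.

The procedure $\Search(x)$ is Dijkstra's algorithm with bundles in the queue, ordered by these triples. When it extracts a bundle, it runs the phases for that bundle. If the bundle is gated or becomes anchored, it is the exit and the search stops. Otherwise phase $\kappa$ has stored all its neighbors and determined when its edges were covered. This identifies its core edges, and the bundles of newly reached vertices enter the queue.

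Thus $\Search(x)$ is one run up to phase $\kappa$. Once $x$ is stored, it takes $\tO(Q\bar E)$ probes. It finds $r(x)$, the exit, $B(x)$, and shortest paths to these, or it finds that $r(x)=\infty$. It reaches $\tO(Q)$ vertices, so a finite $r(x)$ is $\tO(QW)$.

\subsection{The contracted graph and its stretch}\label{sec:build}
We build a rooted forest whose \emph{nodes} are located at vertices of $H$. A tree edge either runs along an edge of $H$ and has its length, or joins two nodes at one vertex and has length zero.

The \emph{attachment} at $x$ of a main edge of class $\lambda$ is a node, defined as follows. It is the segment containing its dart if $(x,\lambda)$ is gated, the node $[x,\lambda]$ if that bundle is ungated and finally anchored, and the node $\langle x,\star\rangle$ otherwise. The \emph{node of an anchored bundle} is $[x,\lambda]$, or the segment of its first gate if it is gated.

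\rulebox{\textbf{Nodes and their parents.}
\begin{compactitem}
\item Each vertex $z$ of $H'$ has a root $\langle z\rangle$.
\item Each segment is a node. Its parent is $\langle z\rangle$, where its gate leads to $z$.
\item Each ungated anchored bundle has a node $[x,\lambda]$. Let $xy$ be its pointer. The parent is $\langle y\rangle$ if $xy$ was an escape edge to a vertex promoted in that phase, and otherwise it is the attachment of $xy$ at $y$.
\item If $r(x)<\infty$, there is a node $\langle x,\star\rangle$. If the exit of $x$ is at $x$, the parent is the node of that bundle. Otherwise it is $\langle y,\star\rangle$, where $y$ is next on the path to the exit found by $\Search(x)$.
\item For $z\in B(x)$ there is a node $\langle x,z\rangle$. Its parent is $\langle x,\star\rangle$ if $z=x$. Otherwise it is $\langle y,z\rangle$, where $y$ is next on the path to $z$ found by $\Search(x)$.
\end{compactitem}
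\textbf{Links.}
\begin{compactenum}[(L1)]
\item An edge with both ends in $Z_0$ links their roots. A main edge that is marked or never covered links its two attachments, if they exist.
\item $\langle x,\star\rangle$ is linked to each $\langle x,z\rangle$, and to the node of each anchored bundle at $x$.
\item Segments whose gates are tied are linked.
\end{compactenum}}

Along pointers, the pair (phase, route length) decreases. Along the edges of $K$, the distance to the target decreases. So the parents do form a forest.

A link of type (L1) has the length of its edge, and the other links have length zero. The \emph{depth} of a node is the length of its path to the root. Each link becomes an edge of $H'$ between the roots of its two nodes. The length of this edge is the length of the link plus the two depths. It is the length of a walk in $H$, so distances do not decrease.

\begin{proof}[Proof of Lemma~\ref{lem:reduce}, parts (i) and (ii)]
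A segment of class $\lambda$ has depth $\lambda$. A chain of pointers uses at most $2k+1$ edges per phase, so $[x,\lambda]$ has depth $k^{O(1)}\lambda$. It follows that $\langle x,\star\rangle$ has depth $k^{O(1)}r(x)$. So does $\langle x,z\rangle$, because $r(z)\le2r(x)$.

\textbf{(i) Size.} The lengths are $\tO(QW)\le qQW$. The expected number of vertices is $O(\nu/Q)$, and Markov's inequality applies.

\textbf{(ii) Stretch.} Let $\pi(x)$ be the root of $\langle x,\star\rangle$, and let $\pi(x)=x$ on $Z_0$. The root of $\langle x,z\rangle$ is $\pi(z)$. So (L2) gives $\dist_{H'}(\pi(x),\pi(z))\le k^{O(1)}r(x)$ for $z\in B(x)$.

If $(x,\lambda)$ is anchored, then $r(x)\le\lambda$. By one link of type (L2) and at most $h$ links of type (L3), the root of $[x,\lambda]$, or of any segment of the bundle, is within $k^{O(1)}\lambda$ of $\pi(x)$. Call this property $(*)$.

Take a shortest $s$--$t$ path in $H$. Replace each edge between ordinary vertices by the best parallel edge of its class, and then each covered unmarked edge by a detour. The resulting walk has length $O(k)\dist_H(s,t)$. Each of its edges is either a core edge, or has each end in $Z_0$ or in an anchored bundle. Call edges of the second kind \emph{anchored}.

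An anchored edge $xy$ of the walk is a gate's edge or gives a link (L1). By $(*)$, it satisfies $\dist_{H'}(\pi(x),\pi(y))\le k^{O(1)}\lambda$. The first edge of the walk is anchored, since $s\in Z_0$. So every maximal subwalk $P$ of core edges starts at a vertex $u$ entered by an anchored edge of some class $\lambda'$, and $r(u)\le\lambda'$. Each edge $xy$ of $P$ gives a link (L1), and $(*)$ yields $\dist_{H'}(\pi(x),\pi(y))\le k^{O(1)}(r(x)+\lambda)$. By Lemma~\ref{lem:jump} in $K$, the subwalk contributes $k^{O(1)}(|P|+\lambda')$. Summing over the walk proves (ii).
\end{proof}

\subsection{Accessing the contracted graph}\label{sec:access}
Each tree edge and each link has two \emph{ends}. We \emph{file} an end at a node located at $x$ under a dart of $x$. If the tree edge or link runs along an edge of $H$, we use the dart of that edge. Otherwise we use the gate if the node is a segment, and the head if it is not. Each root has one more end, filed under the head, which will be its head in $H'$.

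The \emph{range} of a node is the set of darts at its vertex. For a segment, it is only the stretch from its gate to the next gate of the bundle. All ends at a node are filed in its range. By the bounds on bunches and ties, each dart holds $\tO(q)$ ends and lies in $\tO(q)$ ranges.

\paragraph{Decoding a dart}
The procedure $\Decode(e)$ lists the ends filed under $e$ in a fixed order. For each, it gives the two nodes and the dart holding the opposite end. For links it also gives the two roots and depths. At a vertex of $Z_0$, or on a loop, one call to $\Get$ suffices. There are three other cases.
\begin{compactenum}[(a)]
\item \emph{The head of an ordinary vertex $x$.} Store $x$, which reveals $E(x)$ and whether $x$ is ever promoted. Run $\Search(x)$, and run all phases for each bundle of $x$.
\item \emph{A gate.} Find its ties. If it is the first gate of its bundle, also decode the head.
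\item \emph{An edge with two ordinary ends.} Perform both look-backs, and stop if the edge is not main. Store each end whose bundle is ungated. Run the phases at the free ends for as long as the edge is live, using Observation~\ref{obs:cover} to detect covering. If the edge is marked, or has an ungated end that is ever promoted, complete all phases at both ends. If it is a core edge, run $\Search$ at both ends.
\end{compactenum}
Case (c) finds every pointer along the edge. Indeed, a pointer chosen in phase $i$ is either live at the start of that phase, or is a covered edge to a promoted vertex, and both bundles of a covered edge are ungated. An unmarked edge that is never covered stays live until both ends are anchored, so its attachments are found too.

It remains to find roots and depths. For a segment they are read from its gate. For a node $[x,\lambda]$ anchored in phase $i$, we follow $O(k\kappa)$ pointers, each found by a run up to phase $i$. Every vertex that we must store or scan on the way was read in full by an inspection in the preceding run. So this takes $\tO(Qp_i\bar E)$ probes. For $\langle x,\star\rangle$, we know the exit and its distance, and we continue from the node of the exit. For $\langle x,z\rangle$, we run $\Search(z)$ and continue from $\langle z,\star\rangle$. Here too, any vertex other than $x$ that we read was read in full by the preceding run. These last two cases take $\tO(Q\bar E)$ probes.

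\begin{lemma}\label{lem:decode}
Restricted to the high-probability events above, the expected number of probes for decoding every dart of $H$ once is $\tO(q^2QC)$.
\end{lemma}
\begin{proof}
A head takes $O(E(x))+\tO(qQ\bar E)$ probes and is decoded $O(\log n)$ times. Look-backs and ties take $\tO(qQC)$ probes in total, by Lemma~\ref{lem:blocks}. In case (c), storing an ungated end costs no more than its look-back, which went all the way around.

An edge that is live at the start of phase $i$ pays $\tO(Qp_i\bar E)$ probes for that phase and the pointers that follow it. By Lemma~\ref{lem:live}, the expected total for the phase is
\[\tO(q^2\nu/p_i)\cdot\tO(Qp_i\bar E)=\tO(q^2QC).\]
The remaining work in case (c) takes $\tO(Q\bar E)$ probes per edge. In expectation it is done for $\tO(q^2\nu)$ marked edges and for $\tO(\Delta\nu/Q)=\tO(\nu)$ edges in ungated bundles of promoted vertices.
\end{proof}

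\begin{proof}[Proof of Lemma~\ref{lem:reduce}, part (iii)]
Order the ends at each node cyclically, first by their darts and then by the order of $\Decode$. A \emph{step} moves from an end to the next end at the same node, by walking through the range and decoding darts. To tour a tree, take a step; if the end reached belongs to a tree edge, move to its opposite end; and repeat. This is the usual Euler tour. It takes every step of the tree once before returning to its start.

The darts of a vertex of $H'$ are the head and the link ends of its tree, in the order of the tour. Such a dart is named by a dart of $H$ and an index. The procedure $\Get$ for $H'$ decodes that dart, and follows the tour forwards and backwards to the nearest darts of $H'$.

Calling it on all darts takes every step once in each direction. Each dart of $H$ holds $\tO(q)$ ends and lies in $\tO(q)$ ranges, so it is decoded $\tO(q)$ times. By Lemma~\ref{lem:decode} and Markov's inequality, the cost is at most $q^4QC$ with probability $1-o(1)$. A run stores $\tO(Q)$ vertices of $\tO(Q)$ words each, and look-backs, scans and tours keep $\tO(q)$ words. All other computation is polynomial in the stored data. This gives the bounds on memory and time.
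\end{proof}

\subsection{Putting everything together}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\kappa=\lceil c/\delta\rceil$ for a large absolute constant $c$, so that $S/q^2\ge Q$. Starting from $H_0=G$, apply Lemma~\ref{lem:reduce} repeatedly with independent seeds. The bounds for $H_i$ are
\[\nu_i=n(q/Q)^i\qquad\text{and}\qquad C_i=O(m)\,(q^4Q)^i.\]
Stop at the first $L$ with $\nu_L\le S/q^2$. Since $Q/q\ge n^{1/(2\kappa)}$, we have $L\le2\kappa$. Since $\nu_{L-1}>S/q^2$, we have $Q^{L-1}<q^{L+1}n/S$, and therefore
\[C_L\le O(mn/S)\cdot Q\,q^{5L+1}\le O(mn/S)\cdot Q^{12}.\]
All costs and lengths stay within $n^{O(1)}$, and all $L$ applications succeed with probability $1-o(1)$.

Collect the vertices of the component of $s$ in $H_L$ by a graph search. Apply Lemma~\ref{lem:stream} to that component, generating each pass with $\Get$. This uses $\tO(q\nu_L)=o(S)$ words and $O(C_L)$ probes. Every call at every depth of the recursion contains a probe, so the time is $C_L\,Q^{O(1)}$. The recursion and the seeds occupy $Q^{O(1)}$ words. For large $c$, the time is $O(mn^{1+\delta}/S)$ and the memory is at most $S$. The stretch is $k^{O(L)}=(2/\delta)^{O(1/\delta)}$.

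We output $\infty$ if $t$ is not found or a resource bound is exceeded. The graphs $H_i$ are defined for every seed and never shorten the $s$--$t$ distance, so the output is never too small. Repeating $O(\log n)$ times and taking the minimum gives high probability; the extra factor is absorbed by the choice of $c$.
\end{proof}

\section{Bounded Independence}\label{sec:indep}
A random polynomial of degree $\tau-1$ over a field of size $2^{\Theta(\log n)}$ is a $\tau$-wise independent hash function. It takes $O(\tau)$ words to store and $\tO(\tau)$ time to evaluate. We use the following tail bound.

\begin{fact}[Bellare and Rompel~\cite{BeR}]\label{fact:tail}
Let $\tau\ge4$ be even, and let $X$ be a sum of $\tau$-wise independent variables in $[0,1]$ with mean $\mu$. Then $\Pr[|X-\mu|\ge a]\le8\big((\tau\mu+\tau^2)/a^2\big)^{\tau/2}$ for every $a>0$.
\end{fact}

\paragraph{Levels and the set $Z_0$}
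We used only two properties of these choices. A sum of indicators with mean a large multiple of $\log n$ is positive w.h.p., and a sum with mean at most one is $O(\log n)$ w.h.p. Both follow from Fact~\ref{fact:tail} with $\tau=\Theta(\log n)$. The set on which coin $j$ is examined may depend on earlier coins. So, as in the rank construction of~\cite{PRVY}, each coin index gets its own independent hash function. In Section~\ref{sec:sqrt}, the set $Z$ and the pairwise independent functions are stored explicitly. This completes the proof of Theorem~\ref{thm:array}.

\paragraph{The values $R_i(y)$}
Let these be uniform on the multiples of $2^{-b}$ in $(0,1]$, where $b=\Theta(\log n)$ and $2^b\ge Q$. The probabilities $p_i$ are unchanged. Promotion probabilities decrease by a factor of at most two, which affects only constants. Generate the values by a $Q^3$-wise independent function of $(i,y)$.

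Condition on Lemma~\ref{lem:blocks}(i), and cut a run off when it exceeds the bounds of Lemma~\ref{lem:run}. It then reads $\tO(Q\Delta)<Q^3/2$ values. A computation that adaptively reads at most $Q^3$ values has the same distribution as under full independence. So each run exceeds its bounds with the same probability as before. Unless that happens, two runs determine whether a given edge is live in a given phase and whether it is marked. Thus the expectations in Lemma~\ref{lem:live} change by $o(1)$. Each promotion depends on a single value, so the expected number of promoted vertices is unchanged. This completes the proofs of Lemma~\ref{lem:reduce} and Theorem~\ref{thm:main}.

\section{Lower Bounds}\label{sec:lower}
\paragraph{The overall argument}
We hide somewhat more than $\sigma$ bits in the edge lengths, so that recovering them takes $\Omega(m)$ probes. The distance array repeats these bits $\Omega(n/\sigma)$ times. The algorithm cannot remember them, so it must recover them every time.

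\paragraph{The input distribution}
Let $b=20\sigma+12$, and let $n'$ be the largest multiple of $b$ that is at most $n/2$. Then $n'\ge n/4$. Split $[n']$ into $b$ \emph{groups} by residue modulo $b$. Take two further disjoint sets $P$ and $F$ of $d$ vertices each, with $s\in P$. Connect each group, and each of $P$ and $F$, by a path of unit edges. Attach all remaining vertices to $s$ by unit edges.

Add all edges between $[n']$ and $P\cup F$. Each group has $N=2dn'/b$ such \emph{candidate} edges. Independently in each group, one uniformly random candidate gets length $1$, and the rest get length $\lceil\alpha\rceil n+1$. The \emph{bit} of the group tells whether its unit candidate leads to $P$. If it does, the vertices of the group are within distance $n$ of $s$. If not, they are farther than $\alpha n$. Hence each of the first $n'/b$ blocks of $b$ correct outputs reveals all the bits. The underlying graph is fixed and has $m=\Theta(nd)$ edges.

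\begin{lemma}\label{lem:tree}
A deterministic decision tree with at most $bN/32$ probes outputs all $b$ bits correctly with probability at most $2\cdot2^{-b/4}$.
\end{lemma}
\begin{proof}
At most $b/8$ groups have more than $N/4$ candidates probed. While at most $N/4$ candidates of a group have been probed, the next probe discovers its unit candidate with probability at most $4/(3N)$. The number of such discoveries is dominated by a binomial variable of mean at most $b/24$. It reaches $b/4$ with probability at most $(e/6)^{b/4}\le2^{-b/4}$.

Otherwise, at least $b/2$ groups have at most $N/4$ candidates probed and an undiscovered unit candidate. Given the answers, these unit candidates are independent and uniform among the unprobed ones. Each of their bits is guessed with probability at most $2/3$, and $(2/3)^{b/2}\le2^{-b/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
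We may assume that the algorithm makes fewer than $n^3$ probes. Give it a fresh random tape after each probe and each output, indexed by the numbers of probes and outputs so far. Fix these tapes so that it succeeds with probability at least $2/3$ over our distribution.

At the start of a block of outputs, its state is described by its memory and the two counters. There are at most $2^\sigma n^4\le2^{5\sigma}$ states. Each state defines a decision tree: continue the computation for at most $bN/32$ probes, and read the bits from the next $b$ outputs. By Lemma~\ref{lem:tree}, the probability that any of these trees is correct is at most $2^{5\sigma+1-b/4}=1/4$.

So on some input the algorithm succeeds although none of the trees is correct. On that input each of the $n'/b$ blocks takes more than $bN/32=dn'/16$ probes. The total is $\Omega(dn^2/b)=\Omega(mn/\sigma)$.
\end{proof}

\end{document}
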